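\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem*{qrh}{Quasi-Riemann Hypothesis}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\jt}{\langle t\rangle}

\title{M\"obius Sums under the Riemann Hypothesis in Large Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how much cancellation the Riemann hypothesis forces in the M\"obius function of an $L$-function of degree $d$. Let $\theta_d$ be the infimum of the exponents $\theta$ for which the bound $\sqrt{x}\exp((\log x)^{\theta})$ follows from the Euler product, the Ramanujan bound, the functional equation and the Riemann hypothesis. For the Riemann zeta function, Soundararajan obtained every exponent above $1/2$. We prove that
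\[
1-\frac{8}{d}\le\theta_d\le 1-\frac{1}{d+1}\qquad(d\ge17).
\]
Hence Soundararajan's bound does not extend to any degree $d\ge17$, and no exponent below $1$ works in all degrees. The lower bound comes from entire Euler products over the rational primes whose nontrivial zeros are all simple and on the critical line. Their construction uses the recently proved zero-free half-plane $\Re s>7/8$ for $\zeta(s)$.
\end{abstract}

\section{Introduction}

Cancellation in the M\"obius function is one of the oldest measures of the strength of the Riemann hypothesis (RH). Littlewood \cite{Lit} showed that RH is equivalent to $M(x)=\sum_{n\le x}\mu(n)\ll x^{1/2+\varepsilon}$. Efforts to replace $x^\varepsilon$ by something smaller led to Soundararajan's theorem \cite{Sound} that RH implies
\begin{equation}\label{eq:sound}
M(x)\ll\sqrt{x}\exp\big((\log x)^{1/2+o(1)}\big).
\end{equation}
The exponent $1/2$ has not been lowered since, although $M(x)/\sqrt x$ is conjectured to grow only like a power of $\log\log\log x$ \cite{Ng}. Proofs of bounds such as \eqref{eq:sound} rest on the Euler product, the functional equation and the location of the zeros. We study how far these properties can go. Do they give the exponent $1/2$ for every $L$-function? Could they give a much smaller one?

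A convincing counterexample has to meet four requirements. First, it needs an Euler product over the rational primes that obeys the Ramanujan bound, since moments of sums over primes drive the known proofs. Second, it needs an exact functional equation with the usual gamma factors, since these fix the density of the zeros. Third, it must provably satisfy RH, since a single zero off the line makes the M\"obius sums large for a trivial reason. Fourth, its zeros should be simple, so that the usual supplement to RH does not exclude it.

We construct such examples in every degree $d\ge17$. For any given $\theta<1-8/d$, their M\"obius sums are not $O(\sqrt{x}\exp((\log x)^\theta))$. We also prove that every exponent above $1-1/(d+1)$ is admissible in degree $d$. Thus the best exponent tends to $1$, and we determine its distance from $1$ up to a constant factor. We do not determine it exactly, and the examples say nothing about the true size of $M(x)$ for $\zeta$ itself.

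Section~\ref{sec:related} reviews earlier work. Section~\ref{sec:setting} sets up the problem. Section~\ref{sec:method} gives the construction and the results. The longer proofs are in Appendix~\ref{app}.

\section{Related Work}\label{sec:related}

Upper bounds for $M(x)$ under RH have come from two methods. The first bounds $1/\zeta$ pointwise, and gave Titchmarsh \cite{Tit} the estimate $\sqrt x\exp(C\log x/\log\log x)$. The second uses the rarity of clusters of zeros. With it Maier and Montgomery \cite{MM} reached the exponent $39/61$, and Soundararajan \cite{Sound} reached $\sqrt{x}\exp((\log x)^{1/2}(\log\log x)^{14})$. Balazard and de Roton \cite{BR} and Bui and Florea \cite{BF} lowered the power of $\log\log x$. Our upper bound adapts Soundararajan's argument to degree $d$. As in \cite{CC,BF}, we bound the reciprocal of the $L$-function with a bandlimited majorant. The majorant we use appears in \cite{CChM}.

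The known lower bounds are far smaller. A zero of order $m$ on the critical line gives $\Omega(\sqrt x(\log x)^{m-1})$. For $\zeta$, Odlyzko and te Riele \cite{OtR} disproved the Mertens conjecture. We know of no published example of an $L$-function satisfying RH whose M\"obius sums exceed $\sqrt x$ by more than a power of $\log x$.

Beurling's generalized primes are a standard source of examples that limit a method. Diamond, Montgomery and Vorhauer \cite{DMV} used them to show that the classical zero-free region is optimal in that setting; see \cite{BDR} for more recent constructions. These examples come with neither rational primes nor a functional equation. From \cite{DMV} we take the idea of inserting explicit factors at a sparse sequence of heights. Our factors imitate a zero of order about $\log T/\log\log T$ at height $T$, which is the largest order of magnitude that RH allows \cite{GG}.

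To keep the zeros on the line we write our function as $E+XE^*$, with the first term dominant to the right of the line. This is the Hermite--Biehler mechanism \cite{dB}. Gonek \cite{Gon} used a related device with finite Euler products to approximate $\zeta$. Here the sum must itself be an Euler product, which we arrange by a fixed point argument. That step relies on OpenAI's zero-free half-plane \cite{OAI}.

\section{Background and Problem Setting}\label{sec:setting}

Throughout, $p$ is a prime and $s=\frac12+z$ with $z=y+it$. We put
\[
\jt=|t|+3,\qquad \LL(t)=\log\jt,\qquad f^*(z)=\overline{f(-\bar z)},\qquad \Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2).
\]

\begin{definition}[$L$-functions satisfying RH]
The class $\CC_d$ consists of the Euler products
\[
F(s)=\prod_p\prod_{j=1}^d\big(1-\alpha_j(p)p^{-s}\big)^{-1}\quad(\Re s>1),\qquad |\alpha_j(p)|\le1,
\]
with the following property. There are an integer $r\ge0$, a number $\omega$ with $|\omega|=1$, and a gamma factor
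\[
\gamma(s)=q^{s/2}\prod_{j=1}^d\Gamma_{\mathbb R}(s+\mu_j),\qquad q>0,\quad \Re\mu_j\ge0,
\]
such that $\xi(s)=(s(s-1))^r\gamma(s)F(s)$ is entire of order at most one, satisfies $\xi(s)=\omega\overline{\xi(1-\bar s)}$, and has all its zeros on $\Re s=\frac12$.
\end{definition}

These functions belong to the Selberg class \cite{Sel}. Write $1/F(s)=\sum\mu_F(n)n^{-s}$ and $M_F(x)=\sum_{n\le x}\mu_F(n)$. The quantity of interest is
\[
\theta_d=\inf\Big\{\theta>0:\ M_F(x)\ll_F\sqrt x\exp\big((\log x)^\theta\big)\text{ for every }F\in\CC_d\Big\}.
\]

\subsection{Sums over primes}

The following is part of the main theorem of the preprint \cite{OAI}. It is the only recent result that we use, and it enters only the lower bound.

\begin{qrh}[\cite{OAI}]
The function $\zeta(s)$ has no zeros in $\Re s>7/8$.
\end{qrh}

It enters through the first of two standard lemmas, both proved in Appendix~\ref{app:other}.

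\begin{lemma}\label{lem:R}
The function $R(w)=\sum_p(\log p)p^{-1-w}-1/w$ extends holomorphically from $\Re w>0$ to $\Re w>-1/8$. For each $\delta<1/8$ we have $R(w)\ll_\delta\LL(\Im w)$ in $\Re w\ge-\delta$.
\end{lemma}

\begin{lemma}[Large Values]\label{lem:large}
Let $Q(t)=\sum_{p\le P}c_pp^{-it}$, let $j\ge1$ be an integer, and let $S\ge\max(2,P^j)$ and $\lambda>0$. The number of integers $|n|\le4S$ with $\max_{n\le t\le n+1}|Q(t)|>\lambda$ is
\[
\ll S\log S\,\Big(j\lambda^{-2}\sum_p|c_p|^2\Big)^j,
\]
with an absolute implied constant.
\end{lemma}

\section{Euler Products with Large M\"obius Sums}\label{sec:method}

\textbf{Completing an Euler Product:} Fix $d\ge17$, the shifts $\mu_j$ and the root number $\omega$. The conductor $q$ will be large. For $f(z)=F(\frac12+z)$, the functional equation reads $f=Xf^*$, where
\[
X(z)=\omega\,\overline{\gamma(\tfrac12-\bar z)}\big/\gamma(\tfrac12+z).
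\]
We have $XX^*=1$ and $|X(it)|=1$. For $|y|\le1/4$ and $q\ge3$, Stirling's formula gives
\begin{equation}\label{eq:X}
|X(z)|\asymp(q\jt^d)^{-y},\qquad X'(z)/X(z)\ll\log q+\LL(t),
\end{equation}
uniformly in $q$. Every function $E+XE^*$ satisfies the functional equation. We start from an Euler product $E_0$ that has no functional equation, and correct its coefficients until it takes this form.

\begin{definition}[Seed]\label{def:seed}
Let $0<c<1/16$ and $\varepsilon>0$. A $(c,\varepsilon)$-seed is a function $E_0$, holomorphic in a neighborhood of $y\ge-c$, with these properties.
\begin{enumerate}
\item[(a)] For $y>1/8$ we have $E_0(z)=\exp(\sum_pb_pp^{-1/2-z})$, where $|b_p|\le\frac1{10}p^{-3/8}\log p$.
\item[(b)] $E_0$ has no zeros in $y\ge0$. For some $C$, we have $|E_0|\ll\jt^C$ in $y\ge-c$ and $|E_0|\gg\jt^{-C}$ in $0\le y\le c$.
\item[(c)] With $V=E_0^*/E_0$, the function $\jt^{4\varepsilon-dc}\big(|V(c+it)|+|V'(c+it)|\big)$ is bounded and integrable.
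\end{enumerate}
\end{definition}

\textbf{Notation:} Let $\BB$ be the space of locally absolutely continuous $g:\mathbb R\to\mathbb C$ with
\[
\|g\|=\int|g(t)|\LL(t)\,dt+\|g\|_\infty+\|g'\|_2<\infty.
\]
It is a Banach algebra under pointwise multiplication. Put $\hat g(u)=\frac1{2\pi}\int g(t)e^{itu}dt$. Then $|\hat g|\le\|g\|$, and $\|\hat g\|_1\ll\|g\|$ by Plancherel's theorem and the Cauchy--Schwarz inequality.

Given a seed and $g$ with $\|g\|\le1/10$, define
\begin{equation}\label{eq:ap}
a_p=b_p+\hat g(\log p)\,p^{c-1/2}\log p,\qquad
P_p(Z)=1-a_pZ-\overline{a_p}Z^{d-1}+Z^d,
\end{equation}
and $F_g(s)=\prod_pP_p(p^{-s})^{-1}$. Note that $|a_p|\le\frac15p^{-3/8}\log p\le\frac15$. We also define
\begin{align*}
G^+_g(z)&=\int_0^\infty\hat g(u)e^{-(z-c)u}du&&(y\ge c),\\
G^-_g(z)&=\int_{-\infty}^0\hat g(u)e^{-(z-c)u}du&&(y\le c),\\
K_g(z)&=\frac1{2\pi}\int g(\tau)R(z-c-i\tau)\,d\tau&&(y>c-\tfrac18),\\
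H_g(z)&=\sum_p\Big(-\log P_p(p^{-1/2-z})-a_pp^{-1/2-z}\Big)&&(y>-\tfrac18),
\end{align*}
and $J_g=K_g+H_g-G_g^-$ on the strip $|y|\le c$.

We will show that $F_g(\frac12+z)$ continues to $y>c$, with boundary values $E\,e^{g(t)}$ on $y=c$, where $E=E_0e^{J_g}$. These agree with $E+XE^*$ exactly when $e^g=1+XE^*/E$. Algorithm~\ref{alg} solves this equation by repeated correction.

\begin{algorithm}
\caption{turns a seed into an Euler product with a functional equation.}\label{alg}
\begin{algorithmic}
\STATE \textbf{Input:} a $(c,\varepsilon)$-seed $E_0$ and a large conductor $q$
\STATE $g_0\gets0$
\FOR{$n=0,1,2,\dots$}
\STATE $E\gets E_0\exp(J_{g_n})$
\STATE $g_{n+1}(t)\gets\log\big(1+(XE^*/E)(c+it)\big)$
\ENDFOR
\STATE \textbf{Output:} $F_g$, where $g=\lim g_n$ in $\BB$
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Main]\label{thm:main}
Let $d\ge17$ and $0<\theta<1-8/d$. Fix $\mu_1,\dots,\mu_d$ with $\Re\mu_j\ge0$, and $\omega$ with $|\omega|=1$. For every sufficiently large $q$ there is an entire $F\in\CC_d$ with these data such that
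\begin{enumerate}
\item $|\alpha_j(p)|=1$ for all $j$ and $p$;
\item all zeros of $\xi$ are simple;
\item $\displaystyle\limsup_{x\to\infty}\frac{|M_F(x)|}{\sqrt x\exp((\log x)^\theta)}=\infty$.
\end{enumerate}
In particular $\theta_d\ge1-8/d>1/2$.
\end{theorem}

\begin{remark}
The constant $7/8$ is not essential. With only a zero-free half-plane $\Re s>1-\delta_0$, where $0<\delta_0\le1/8$, the same proof gives $\theta_d\ge1-1/(\delta_0d)$ for $d>2/\delta_0$.
\end{remark}

The theorem follows from the next three propositions.

\subsection{Zeros}

\begin{proposition}[Completion]\label{prop:complete}
Let $E_0$ be a $(c,\varepsilon)$-seed. For all large $q$, Algorithm~\ref{alg} converges. Its output is an entire function $F\in\CC_d$ with properties 1 and 2 of Theorem~\ref{thm:main}, and
\[
|F(\tfrac12+z)|\ll\jt^{\varepsilon}|E_0(z)|\qquad(0\le y\le c).
\]
\end{proposition}

\subsection{Small values}

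By Proposition~\ref{prop:complete}, $F$ inherits the small values of its seed. We can make these as small as a negative power of the height.

\begin{proposition}[Seeds with Small Values]\label{prop:seed}
Let $0<\kappa<d/8-1$ and $\beta>0$. There is $c$ such that, for every small $\varepsilon>0$, there are a $(c,\varepsilon)$-seed $E_0$ and sequences $T_k\to\infty$ and $\eta_k\sim(\log T_k)^{-\beta}$ with
\[
|E_0(\eta_k+iT_k)|\ll T_k^{-\kappa\beta+2\varepsilon}.
\]
\end{proposition}

\begin{proposition}\label{prop:mellin}
Let $F\in\CC_d$ and $0<\theta<1$. If $M_F(x)\ll\sqrt x\exp((\log x)^\theta)$, then for $0<\eta\le1$
\[
\log\big|1/F(\tfrac12+\eta+it)\big|\le\LL(t)+O\big(\eta^{-\theta/(1-\theta)}\big).
\]
\end{proposition}

\begin{proof}
The identity $1/F(s)=s\int_1^\infty M_F(x)x^{-s-1}dx$ extends to $\Re s>\frac12$. Since $u^\theta-\eta u/2\le(2/\eta)^{\theta/(1-\theta)}$ for $u\ge0$, we get
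\[
\big|1/F(\tfrac12+\eta+it)\big|\ll\jt\int_0^\infty e^{u^\theta-\eta u}du\le\frac{2\jt}{\eta}\exp\big((2/\eta)^{\theta/(1-\theta)}\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
As $\theta/(1-\theta)<d/8-1$, we can choose $\kappa$, then $\beta$, then a small $\varepsilon$ with
\[
\frac{\theta}{1-\theta}<\kappa<\frac d8-1,\qquad\frac1\kappa<\beta<\frac{1-\theta}{\theta},\qquad\kappa\beta-3\varepsilon>1.
\]
Propositions~\ref{prop:complete} and~\ref{prop:seed} give $F$ with properties 1 and 2 such that
\[
\log\big|1/F(\tfrac12+\eta_k+iT_k)\big|\ge(\kappa\beta-3\varepsilon)\log T_k-O(1).
\]
Suppose property 3 fails. Since $\beta\theta/(1-\theta)<1$, Proposition~\ref{prop:mellin} bounds the left side by $(1+o(1))\log T_k$. This is a contradiction.
\end{proof}

\begin{remark}
Our examples have $\sum|a_p|^2/p<\infty$, whereas Selberg \cite{Sel} conjectured that $\sum_{p\le x}|a_p|^2/p$ grows like a positive integer times $\log\log x$. If $\zeta$ satisfies RH, adding that condition does not restore \eqref{eq:sound}. Indeed, $\zeta F$ then lies in $\CC_{d+1}$ and has prime coefficients $1+O(p^{-3/8}\log p)$. The proof above applies to it, because RH gives $|\zeta(\frac12+\eta_k+iT_k)|\le T_k^{o(1)}$.
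\end{remark}

\subsection{Upper bound}

\begin{theorem}\label{thm:upper}
Let $d\ge1$ and $F\in\CC_d$. There is $C=C(F)$ such that for large $x$
\[
|M_F(x)|\le\sqrt x\exp\Big(C(\log x)^{\frac d{d+1}}(\log\log x)^{\frac{d+4}{d+1}}\Big).
\]
In particular $\theta_d\le1-1/(d+1)$.
\end{theorem}

For $d=1$ this recovers \eqref{eq:sound}.

\section{Conclusion}

The cancellation that RH forces in M\"obius sums weakens as the degree grows. We have shown that $1/(d+1)\le1-\theta_d\le8/d$ for $d\ge17$, and that assuming simple zeros does not change these bounds. A proof of \eqref{eq:sound} for automorphic $L$-functions of large degree must therefore use more than the properties defining $\CC_d$. The exact value of $\theta_d$ remains open.

\appendix
\section{Proofs}\label{app}

\subsection{Proof of Proposition~\ref{prop:complete}}

\begin{lemma}\label{lem:J}
There is $C_1=C_1(c,d)$ such that the following hold whenever $\|g\|,\|h\|\le1/10$.
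\begin{enumerate}
\item $J_g$ is continuous on $|y|\le c$ and holomorphic inside. There
\[
|J_g|\le C_1(1+\|g\|\LL(t)),\qquad|J_g-J_h|\le C_1\|g-h\|\LL(t).
\]
\item On each line $y=\pm c$, the function $J_g$ is locally absolutely continuous in $t$. There $|\partial_tJ_0|\le C_1$ and
\[
|\partial_t(J_g-J_h)|\le C_1\|g-h\|\LL(t)+b(t)
\]
for some function $b$ with $\|b\|_2\le\|g-h\|$.
\item $F_g(\frac12+z)$ continues to $y>c$ as $E_0\exp(G_g^++K_g+H_g)$. This function is continuous up to $y=c$, where it equals $E_0e^{J_g}e^{g(t)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We estimate the three parts of $J_g$. Both $K_g$ and $G^-_g$ are linear in $g$.

Since $2c<1/8$ and $\LL(t-\tau)\le2\LL(t)\LL(\tau)$, Lemma~\ref{lem:R} gives $K_g\ll\|g\|\LL(t)$ on a half-plane slightly larger than $y\ge-c$. Cauchy's estimate gives the same bound for $K'_g$ on $y\ge-c$.

The function $G_g^-$ is continuous on $y\le c$, holomorphic inside, and bounded by $\|\hat g\|_1\ll\|g\|$. By Plancherel's theorem, on each vertical line in $y\le c$ it has a derivative in $t$ of $L^2$ norm at most $\|g'\|_2$.

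For $H_g$, let $y\ge-1/8$ and $Z=p^{-1/2-z}$, so that $|Z|\le p^{-3/8}$. Put $\rho_p=p^{-3/8}\log p$ and $v=1-P_p(Z)$. Then $|v|\le1/2$ and $v\ll\rho_p|Z|+|Z|^d$. The $p$th term of $H_g$ is
\[
\overline{a_p}Z^{d-1}-Z^d+\big(-\log(1-v)-v\big)\ll\rho_p^2|Z|^2+|Z|^{d-1}.
\]
Replacing $g$ by $h$ changes $a_p$ by at most $\rho_p\|g-h\|$. The expression in parentheses has derivative $O(|v|)$ in $v$, so the term changes by $O(\|g-h\|(\rho_p^2|Z|^2+|Z|^{d-1}))$. These bounds are summable over $p$. Hence $H_g\ll1$ and $H_g-H_h\ll\|g-h\|$ on $y>-1/8$, and their derivatives obey the same bounds on $y\ge-c$. This proves the first two claims.

For $y>c$, absolute convergence gives
\[
\sum_p(a_p-b_p)p^{-1/2-z}=\frac1{2\pi}\int g(\tau)\Big(\frac1{z-c-i\tau}+R(z-c-i\tau)\Big)d\tau=G_g^+(z)+K_g(z).
\]
The function $G^+_g$ is continuous on $y\ge c$, and Fourier inversion gives $G_g^++G_g^-=g(t)$ on $y=c$. The third claim follows.
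\end{proof}

\paragraph{Convergence.}
Here the implied constants do not depend on $q$. Let $\rho=\min(1/10,\varepsilon/C_1)$ and $\|g\|,\|h\|\le\rho$. Then $|e^{\pm J_g}|\ll\jt^\varepsilon$ on $|y|\le c$. Define
\[
W(t)=(XV)(c+it),\qquad j_g(t)=(J_g^*-J_g)(c+it),\qquad B_g=We^{j_g}.
\]
Algorithm~\ref{alg} iterates the map $g\mapsto\log(1+B_g)$. By \eqref{eq:X} and Definition~\ref{def:seed}(c), the function $\jt^{3\varepsilon}(|W|+|W'|)$ has $L^1$, $L^2$ and $L^\infty$ norms $O(q^{-c}\log q)$. By Lemma~\ref{lem:J},
\[
|e^{j_g}|\ll\jt^{2\varepsilon},\qquad|e^{j_g}-e^{j_h}|\ll\|g-h\|\LL(t)\jt^{2\varepsilon}.
\]
We also have $B_g'=(W'+Wj_g')e^{j_g}$ and
\[
(B_g-B_h)'=(W'+Wj_g')(e^{j_g}-e^{j_h})+We^{j_h}(j_g'-j_h').
\]
Bound $j_g'$ and $j_g'-j_h'$ by the second claim of Lemma~\ref{lem:J}. The spare factor $\jt^{-\varepsilon}$ absorbs the powers of $\LL(t)$, and we obtain
\[
\|B_g\|\ll q^{-c}\log q,\qquad\|B_g-B_h\|\ll q^{-c}(\log q)\|g-h\|.
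\]
By its power series, $B\mapsto\log(1+B)$ is $2$-Lipschitz on the ball of radius $1/2$ in $\BB$. So for large $q$ the iteration is a contraction of the ball of radius $\rho$ into itself. Its fixed point $g$ satisfies
\begin{equation}\label{eq:fix}
e^{g}=1+B_g,\qquad|B_g|\le1/2.
\end{equation}

\paragraph{Functional equation.}
Let $F=F_g$, $f(z)=F(\frac12+z)$ and $E=E_0e^{J_g}$. By Lemma~\ref{lem:J} and \eqref{eq:fix}, the boundary values of $f$ on $y=c$ are $E+XE^*$. The latter function is continuous on $|y|\le c$ and holomorphic inside. By Morera's theorem, $f$ extends holomorphically to $y>-c$, and
\[
f=E+XE^*\qquad(-c<y\le c).
\]
Since $XX^*=1$, we have $f=Xf^*$ in the open strip. Thus $\xi=\gamma F$ satisfies the functional equation there and extends to an entire function. So does $F=\xi/\gamma$. In $y\ge0$ our estimates bound $f$ by a fixed power of $\jt$, so $\xi$ has order at most one.

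\paragraph{Zeros.}
In $y\ge c$, the function $f$ is $E_0$ times an exponential and has no zeros. In $0\le y\le c$ write $f=E(1+B)$, where $B=XE^*/E$. Then $|B|=1$ on $y=0$ and $|B|\le1/2$ on $y=c$. By Definition~\ref{def:seed}(b), $B$ grows at most polynomially in between. The Phragm\'en--Lindel\"of principle, applied to $2^{z/c}B(z)$, gives
\begin{equation}\label{eq:inner}
|B(z)|\le2^{-y/c}\qquad(0\le y\le c).
\end{equation}
Hence $f$ has no zeros in $y>0$, and by symmetry all zeros of $\xi$ are on the critical line. Moreover $|f|\le2|E|\ll\jt^\varepsilon|E_0|$ in $0\le y\le c$.

At a multiple zero $it$ of $f$ we would have $B(it)=-1$ and $B'(it)=0$. Then $|B(y+it)|=1+O(y^2)$ as $y\to0$, which contradicts \eqref{eq:inner}.

\paragraph{Local factors.}
We have $P_p(Z)=(1-a_pZ)+Z^{d-1}(Z-\overline{a_p})$. For $|Z|<1$ we have $|Z-\overline{a_p}|<|1-a_pZ|$, so $P_p$ has no roots in the open unit disc. The product of its roots has modulus one. Therefore all the roots lie on the unit circle. \qed

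\subsection{Proof of Proposition~\ref{prop:seed}}

We first find heights near which $R$ is small.

\begin{lemma}\label{lem:T}
Fix $0<\delta<1/8$. For every large $L$ there is $T\in[e^L,2e^L]$ such that
\[
R(-\delta+i(t-T))\ll_\delta\LL(t)\log L\qquad\text{for all real }t.
\]
\end{lemma}

\begin{proof}
Fix $\delta<\delta'<1/8$ and put $S=e^L$ and $P=L^{1/(\delta'-\delta)}$. For $w=-\delta+iv$ define
\[
Q(v)=\sum_{p\le P}\Big(1-\frac pP\Big)\frac{\log p}{p^{1+w}}=\frac1{2\pi i}\int_{\Re u=1}\Big(R(w+u)+\frac1{w+u}\Big)\frac{P^u\,du}{u(u+1)}.
\]
Suppose $S/2\le|v|\le3S$. Move the line to $\Re u=\delta-\delta'$, crossing the poles at $u=0$ and $u=-w$. By Lemma~\ref{lem:R} the new integral is $O(LP^{\delta-\delta'})=O(1)$. So $R(w)=Q(v)+O(1)$.

The sum of the squares of the coefficients of $Q$ is at most an absolute constant $C$. Let $j$ be an integer with $\log L\le j\le j_1=\lfloor L/\log P\rfloor$. By Lemma~\ref{lem:large}, the set of $|v|\le3S$ with $|Q(v)|>j$ is covered by $O(SL(C/j)^j)=O(Se^{-3j})$ unit intervals. Hence the set of $T\in[S,2S]$ for which $|Q(t-T)|>j$ for some $|t|\le e^j$ has measure $O(Se^{-2j})$. These measures sum to $o(S)$, so some $T$ avoids all of these sets.

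If $|t|\le e^{j_1}$, take the least admissible $j$ with $|t|\le e^j$. This gives $R(-\delta+i(t-T))\ll j\ll\LL(t)+\log L$. If $|t|>e^{j_1}$, then $L\ll\LL(t)\log L$, and Lemma~\ref{lem:R} gives the claim.
\end{proof}

\paragraph{Parameters.}
Since $d\ge17$ and $\kappa<d/8-1$, we can choose $\delta<1/8$, $c>1/d$ and $\sigma>0$ with
\[
2c<\delta,\qquad\sigma<\delta-c,\qquad\kappa<d\sigma.
\]
Choose $c_1\in(c,2c)$ so close to $c$ that $\sigma<\delta-c_1$ and $\nu:=\kappa c_1/\sigma<dc$. Let $\varepsilon$ be small enough that
\begin{equation}\label{eq:eps}
dc-8\varepsilon>\max(1,\nu).
\end{equation}
The index $k$ runs over the integers $k\ge k_1$, where $k_1$ is large in terms of all these parameters and $\beta$. Let $L_k=2^k$, let $T_k$ be given by Lemma~\ref{lem:T} for $L=L_k$, and put
\[
Y_k=L_k^{1/\sigma},\qquad m_k=\lfloor\kappa L_k/\log L_k\rfloor,\qquad\eta_k=L_k^{-\beta}.
\]
With the principal square root, define
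\[
\phi_k(z)=e^{-\eta_k}Y_k^{-(z-iT_k)}\exp\big(1-\sqrt{1+z-iT_k}\big),\qquad A(z)=\prod_k(1-\phi_k(z))^{m_k}.
\]

\paragraph{Size of $A$.}
From $\Re\sqrt w=\sqrt{(|w|+\Re w)/2}$ we get
\begin{align}
|\phi_k(z)|&\le eY_k^{-y}\exp\big(-\tfrac12|1+z-iT_k|^{1/2}\big)&&(y\ge-c_1),\label{eq:phi1}\\
|\phi_k(z)|&\le e^{-\eta_k}Y_k^{-y}&&(y\ge0).\label{eq:phi2}
\end{align}
By \eqref{eq:phi1}, $m_k|\phi_k(z)|\le2^{-k}$ whenever $|t-T_k|\ge L_k/2$. So $A$ is holomorphic in $y>-c_1$, and the factors with $|t-T_k|\ge L_k/2$ have a product of modulus $\asymp1$. For each $t$ at most one factor remains. By \eqref{eq:phi1} and \eqref{eq:phi2}, it satisfies
\begin{equation}\label{eq:near}
|1-\phi_k(z)|^{m_k}\ \begin{cases}
\le(4Y_k^{c_1})^{m_k}=T_k^{\nu+o(1)}&(y\ge-c_1),\\
\ge(1-e^{-\eta_k})^{m_k}=T_k^{-\kappa\beta+o(1)}&(y\ge0),\\
=T_k^{o(1)}&(y\ge c/2).
\end{cases}
\end{equation}
Also $0\le1-\phi_k(\eta_k+iT_k)\le\eta_k(2+\log Y_k)$, so
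\begin{equation}\label{eq:small}
|A(\eta_k+iT_k)|\le T_k^{-\kappa\beta+o(1)}.
\end{equation}

\paragraph{Passing to the primes.}
The function $\Phi_k=m_k\log(1-\phi_k)$ is holomorphic in $y>0$, and $|\Phi_k|\le2m_k|\phi_k|$ in $y\ge\delta-c_1$. Define
\[
b_{p,k}=\frac{\log p}{\sqrt p}\cdot\frac1{2\pi i}\int_{\Re w=\delta}\Phi_k(w)p^w\,dw,\qquad b_p=\sum_kb_{p,k}.
\]
By \eqref{eq:phi1}, $b_{p,k}\ll L_k^{1-\delta/\sigma}p^{\delta-1/2}\log p$. As $\sigma<\delta<1/8$ and $k_1$ is large, $|b_p|\le\frac1{10}p^{-3/8}\log p$. For $y>\delta$,
\[
\sum_pb_{p,k}p^{-1/2-z}=\frac1{2\pi i}\int_{\Re w=\delta}\Phi_k(w)\Big(\frac1{z-w}+R(z-w)\Big)dw.
\]
The first part of the integral is $\Phi_k(z)$, by closing the contour to the right. In the second part move the line to $\Re w=y+\delta$. It becomes
\[
\Psi_k(z)=\frac1{2\pi}\int\Phi_k(z+\delta-iv)R(-\delta+iv)\,dv.
\]
This formula defines a holomorphic function on $y>-c_1$. Substitute $v=\tau-T_k$, and apply \eqref{eq:phi1} and Lemma~\ref{lem:T}. In that half-plane we find
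\[
\Psi_k(z)\ll m_kY_k^{c_1-\delta}\log L_k\int e^{-|t-\tau|^{1/2}/2}\LL(\tau)\,d\tau\ll L_k^{1-(\delta-c_1)/\sigma}\LL(t).
\]
The last exponent is negative. Thus $\Psi=\sum_k\Psi_k$ satisfies $|\Psi|\le\varepsilon\LL(t)$ in $y>-c_1$ once $k_1$ is large.

\paragraph{The seed.}
Put $E_0=Ae^\Psi$. We have just verified property (a) of Definition~\ref{def:seed}. Property (b) follows from \eqref{eq:near}, and the required small values follow from \eqref{eq:small}.

For (c), apply Cauchy's estimate to $V=E_0^*/E_0$ on the disc of radius $(c_1-c)/2$ about $c+it$. This disc lies in $c/2<y<c_1$. By \eqref{eq:near} and the bound on $\Psi$,
\[
|V(c+it)|+|V'(c+it)|\ll\begin{cases}T_k^{\nu+4\varepsilon}&\text{if }|t-T_k|\le L_k\text{ for some }k,\\ \jt^{2\varepsilon}&\text{otherwise.}\end{cases}
\]
By \eqref{eq:eps}, $\jt^{6\varepsilon-dc}$ is integrable and $\sum_kL_kT_k^{\nu+8\varepsilon-dc}$ converges. This proves (c). \qed

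\subsection{Proof of Theorem~\ref{thm:upper}}

All constants in this subsection may depend on $F$.

\begin{lemma}\label{lem:point}
Let $F\in\CC_d$, $|t|\ge4$, $0<\eta\le2$ and $1\le U\le\log|t|$. There are coefficients $c_p\ll\log(4/\eta)$, depending only on $F$, $\eta$ and $U$, such that
\[
\log\frac1{|F(\frac12+\eta+it)|}\le\frac{d\log|t|}{U}\log\Big(1+\frac1{\eta U}\Big)+\Big|\sum_{p\le e^U}\frac{c_p}{p^{1/2+it}}\Big|+O\Big(\log^2\frac{4U}\eta\Big).
\]
Moreover, for $\eta\le\eta'\le2$,
\begin{equation}\label{eq:mono}
\log\frac1{|F(\frac12+\eta'+it)|}\le\log\frac1{|F(\frac12+\eta+it)|}+O(\eta'\log|t|).
\end{equation}
\end{lemma}

\begin{proof}
Write the zeros of $\xi$ as $\frac12+it_\rho$, and put $\Pi_y(v)=y/(y^2+v^2)$. For $0<y\le2$, Hadamard's factorization and Stirling's formula give
\begin{equation}\label{eq:had}
\Re\frac{F'}F(\tfrac12+y+it)=\sum_\rho\Pi_y(t_\rho-t)-\frac d2\log|t|+O(1).
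\end{equation}
Dropping the sum and integrating in $y$ proves \eqref{eq:mono}.

The entire function
\[
h_y(v)=\Pi_y(v)\,\frac{\cosh yU-\cos Uv}{\cosh yU-1}
\]
satisfies $\Pi_y\le h_y\ll y^{-2}\Pi_y$ on $\mathbb R$. From $\int\Pi_y(v)e^{-iuv}dv=\pi e^{-y|u|}$ we get $\int h_y(v)e^{-iuv}dv=\pi w_y(|u|)$, where
\[
w_y(u)=\frac{\sinh y(U-u)}{\cosh yU-1}\quad(0\le u\le U),\qquad w_y(u)=0\quad(u>U).
\]
In particular $w_y(0)=1+2/(e^{yU}-1)$ and $0\le w_y(u)\le e^{-yu}(1+2/(yU))$.

Write $-F'/F(s)=\sum\Lambda_F(n)n^{-s}$, so that $|\Lambda_F(n)|\le d\Lambda(n)$. We use the Guinand--Weil explicit formula (\cite[Theorem 5.12]{IK}; see \cite{CCM} for this class of test functions). If $h$ is real on $\mathbb R$, and holomorphic and $O((1+|v|)^{-2})$ in $|\Im v|<1$, then
\begin{align*}
\sum_\rho h(t_\rho)={}&r\big(h(\tfrac i2)+h(-\tfrac i2)\big)+\frac1\pi\int h(v)\Re\frac{\gamma'}\gamma(\tfrac12+iv)\,dv\\
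&-\frac1\pi\Re\sum_n\frac{\Lambda_F(n)}{\sqrt n}\int h(v)n^{-iv}dv.
\end{align*}
Take $h(v)=h_y(v-t)$. The first term is $O(1/y)$, since $e^U\le|t|$. For the second we use
\[
\Re\frac{\gamma'}\gamma(\tfrac12+iv)\le\frac d2\log|t|+\frac d2\log(1+|v-t|)+O(1)
\]
and $\int\Pi_y(v)\log(1+|v|)\,dv\ll y\log(4/y)$. Combining with \eqref{eq:had} gives
\[
\Re\frac{F'}F(\tfrac12+y+it)\le\frac{d\log|t|}{e^{yU}-1}-\Re\sum_{n\le e^U}\frac{\Lambda_F(n)w_y(\log n)}{n^{1/2+it}}+O\Big(\frac{\log(4/y)}y\Big).
\]
Now integrate over $\eta\le y\le2$, and note that $\log|F(\frac52+it)|\ll1$. We have
\[
\int_\eta^2\frac{dy}{e^{yU}-1}\le\frac1U\log\Big(1+\frac1{\eta U}\Big),\qquad
u\int_\eta^2w_y(u)\,dy\le1+2\log\frac2\eta.
\]
So $c_n=\Lambda_F(n)\int_\eta^2w_y(\log n)\,dy$ is $O(\log(4/\eta))$. The higher prime powers contribute $O(\log(4/\eta)\log2U)$, and the lemma follows.
\end{proof}

\paragraph{Choosing the contour.}
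Let $x$ be large and put $\ell=\log x$. Let
\[
k_0=\big\lceil C_0(\ell^d\log^3\ell)^{1/(d+1)}\big\rceil,
\]
where the constant $C_0\ge1$ is fixed below. Let $T_*$ be the power of two in $[x,2x)$, and let $T$ run over the powers of two in $[4,T_*]$. For an integer $k_0\le k\le2\ell$, let $Q_{k,T}(t)$ be the sum over primes in Lemma~\ref{lem:point} with
\[
\eta=k/\ell,\qquad U=\max\big(1,(\log T)/k\big).
\]
For each integer $n\in[T,2T)$, let $k_n$ be the least $k\ge k_0$ such that $|Q_{k,T}(t)|\le k$ whenever $n\le|t|\le n+1$. If $k\ge\log T$, then $U=1$ and $Q_{k,T}\ll\log\ell$. So $k_n$ exists and is at most $2\ell$.

Since $\sum_{p\le e^U}|c_p|^2/p\ll\log^3\ell$, Lemma~\ref{lem:large} gives
\begin{equation}\label{eq:count}
\#\{n\in[T,2T):k_n>k\}\ll T\ell\,\big(C\log^3\ell/k\big)^k\qquad(k\ge k_0).
\end{equation}
In particular there is $N\in[T_*,2T_*)$ with $k_N=k_0$.

As $|\mu_F(n)|\le n^{o(1)}$, Perron's formula gives
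\[
M_F(x)=\frac1{2\pi i}\int_{1+1/\ell-i(N+1)}^{1+1/\ell+i(N+1)}\frac{x^s}{sF(s)}\,ds+O(x^{1/4}).
\]
The integrand is holomorphic in $\Re s>\frac12$. We move the path to $\Re s=\frac12+k_n/\ell$ for $n\le|t|\le n+1$ and $4\le n\le N$, and to $\Re s=\frac12+k_0/\ell$ for $|t|\le4$. Note that $k_4=k_0$. Horizontal segments join these pieces to each other and to the two endpoints.

\paragraph{The middle and the ends.}
The function $F$ has finitely many zeros with $\Re s\ge\frac12$ and $|t|\le5$. So the middle piece contributes at most $\sqrt x\,e^{k_0}\ell^{O(1)}$.

On the end segments $s=\frac12+\eta\pm i(N+1)$ we claim that $\log|1/F|\le o(\ell)$. At $\eta=k_0/\ell$, Lemma~\ref{lem:point} gives the bound $O(k_0\log\ell)$. Inequality \eqref{eq:mono} extends the claim to $\eta\le1/\log\ell$. For larger $\eta$, apply Lemma~\ref{lem:point} with $U=\log\ell$ and bound the sum over primes trivially. Since $N\ge x$, the end segments contribute at most $x^{o(1)}$.

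\paragraph{The remaining pieces.}
Put $\mathcal E(k)=dk\log(1+\ell/k)+C_2k$, an increasing function of $k$. For $T\le|t|\le2T$, our choice of $\eta$ and $U$ gives $(\log|t|)/U\le k+1$ and $1/(\eta U)\le\ell/k$.

If $C_2$ is a large enough constant, Lemma~\ref{lem:point} therefore gives $|x^s/F(s)|\le\sqrt x\,e^{\mathcal E(k_n)}$ on the vertical pieces with index $n$. By \eqref{eq:mono}, the same bound holds on the horizontal pieces at height $\pm n$, with $k_n$ replaced by $\max(k_{n-1},k_n)$. So all these pieces contribute
\[
\ll\sqrt x\sum_{4\le n\le N}e^{\mathcal E(k_n)}/n.
\]
For $k\le2\ell$ we have $1+\ell/k\le3\ell/k$. Hence \eqref{eq:count} gives
\[
\sum_{T\le n<2T}\frac{e^{\mathcal E(k_n)}}n\le e^{\mathcal E(k_0)}+\ell^{O(1)}\sum_{k_0\le k\le2\ell}\Big(\frac{C_3\,\ell^d\log^3\ell}{k^{d+1}}\Big)^k,
\]
where $C_3$ does not depend on $C_0$. Fix $C_0$ with $C_0^{d+1}\ge2C_3$. Then the last sum is at most $1$. There are $O(\ell)$ values of $T$, and $\mathcal E(k_0)\ll k_0\log\ell$. We conclude that $|M_F(x)|\le\sqrt x\exp(O(k_0\log\ell))$, which is the theorem. \qed

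\subsection{Other Proofs}\label{app:other}

\begin{proof}[Proof of Lemma~\ref{lem:R}]
The function $R(w)$ differs from $-\frac{\zeta'}\zeta(1+w)-\frac1w$ by a sum over higher prime powers, which is holomorphic and bounded in $\Re w\ge-1/8$. The quasi-Riemann hypothesis gives the continuation. The bound is clear for $\Re w\ge1$. For $-1\le\Re s\le2$, \cite[Lemma 12.1]{MV} states that
\[
\frac{\zeta'}\zeta(s)=-\frac1{s-1}+\sum_{|\Im\rho-t|\le1}\frac1{s-\rho}+O(\LL(t)),
\]
where $\rho$ runs over the nontrivial zeros. The sum has $O(\LL(t))$ terms. When $\Re s\ge1-\delta$, each has modulus at most $(1/8-\delta)^{-1}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:large}]
Write $Q(t)^j=\sum_{n\le S}e_nn^{-it}$. Each multinomial coefficient is at most $j!$, so $\sum|e_n|^2\le j!\,(\sum|c_p|^2)^j$. Choose a point with $|Q|>\lambda$ in each interval being counted, and split the points into two $1$-separated sets. On each set, the discrete mean value theorem \cite[Theorem 9.4]{IK} bounds the sum of $|Q|^{2j}$ by $O(S\log S\sum|e_n|^2)$. Divide by $\lambda^{2j}$.
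\end{proof}

\end{document}
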